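\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,esint}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Ancient Yamabe Flows]{\textbf{Critical Fast Diffusion and the Classification of Ancient Yamabe Flows with Nonnegative Ricci Curvature}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fast diffusion equation with the Sobolev critical exponent is the conformally flat Yamabe flow on the sphere. We classify its ancient solutions with nonnegative Ricci curvature in every dimension $n\ge3$, assuming no symmetry, growth bound or curvature decay. Apart from the shrinking spheres, they are rotationally symmetric and correspond bijectively to an explicit infinite-dimensional cone of distributions on an interval.

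As an application, we determine which of them are of type I, and we show that, up to symmetries, exactly one is of type II at both poles.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge3$, and set
\[
p=\frac{n+2}{n-2},\qquad \alpha=\frac1{p-1}=\frac{n-2}4,\qquad b=\sqrt\alpha .
\]
Points of $\R^n$ are denoted by $X$. We study positive solutions of the critical fast diffusion equation
\begin{equation}\tag{\textbf{FDE}}\label{FDE}
\partial_tU^p=p(n-1)\Delta U\qquad\text{in }\R^n\times(-\infty,T)
\end{equation}
for which $g(t)=U^{p-1}|\ud X|^2$ extends to a smooth family of metrics on $\Sp^n$. In terms of the scalar curvature $R$, the equation is the Yamabe flow $\partial_tg=-Rg$. We call such a flow, with $T$ maximal, an \emph{ancient solution}. It is of \emph{type I} if $|t|\max|\mathrm{Rm}|$ stays bounded as $t\to-\infty$, and of \emph{type II} otherwise.

The forward behavior is known: as $t\to T$ the metric vanishes and becomes round, by Chow \cite{Ch}, Ye \cite{Ye} and del Pino--S\'aez \cite{DS}. For the backward behavior of fast diffusion on bounded domains, Choi--Jiang--Wang--Xiong \cite{CJWX} recently proved convergence of the rescaled solution to a steady state, either below the Brezis--Turner exponent or under a growth hypothesis. They point to the critical exponent, and to the problem in the whole space, as a setting where more complicated behavior is expected.

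In dimension two the Yamabe flow is the Ricci flow. There, ancient solutions on the sphere automatically have positive curvature, and Daskalopoulos--Hamilton--Sesum \cite{DHS} showed that they are the shrinking spheres and the King--Rosenau solutions. For $n\ge3$ the explicit solution of King \cite{K} persists, but there are others. Daskalopoulos--del Pino--King--Sesum \cite{DDKS1,DDKS2} constructed finite-parameter families of type I solutions by merging two shrinking solitons. Daskalopoulos--del Pino--Sesum \cite{DDS} constructed type II towers of bubbles, whose Ricci curvature changes sign. To our knowledge, no classification was available for $n\ge3$, even among rotationally symmetric solutions with positive curvature.

We give the classification under the single assumption $\Ric\ge0$, which the flow preserves. Our first result is that this assumption forces symmetry.

\begin{thm}\label{thm:sym}
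Let $n\ge3$, and let $g(t)$ be an ancient solution with $\Ric\ge0$. Then either $g(t)$ is a shrinking round sphere, or it becomes invariant under $O(n)$ after a M\"obius transformation independent of $t$. In the second case $g(t)$ has positive sectional curvature, and $|t|^{-1}g(t)$ converges to a round cylinder in $C^\infty_{\rm loc}(\R^n\setminus\{0\})$ as $t\to-\infty$.
\end{thm}

Let $\mathscr A$ be the set of $O(n)$-invariant ancient solutions with $\Ric\ge0$, other than shrinking spheres. With $x=\log|X|$ and $g_{\rm cyl}=\ud x^2+g_{\Sp^{n-1}}$, write
\begin{equation}\label{eq:v}
g(t)=(n-1)(n-2)\,|t|\,v(y,s)^{p-1}g_{\rm cyl},\qquad y=2bx,\quad s=-\log|t|,\quad t<0 .
\end{equation}
The cylinder is $v=1$. We measure the deviation from it by the potential
\begin{equation}\label{eq:z}
z(y,s)=\frac b2\int_\R e^{-b|y-y'|}\bigl(1-v(y',s)^p\bigr)\,\ud y'.
\end{equation}
We say that a function $w(y,s)$ has the distribution $\mu$ as its \emph{trace} if, for all $\chi\in C^\infty(\R)$,
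\begin{equation}\label{eq:trace}
\langle\mu,\chi\rangle=\lim_{r\to\infty}\sqrt{\frac r\pi}\int_{-1}^1(1-\lambda^2)\,\chi(\lambda)\,e^{(1-\lambda^2)r}\,w(2r\lambda,-r)\,\ud\lambda .
\end{equation}
Set
\[
\lambda_0=\min\Bigl\{1,\frac{\sqrt{n-2}}2\Bigr\},\qquad
\mathscr M=\bigl\{\mu\in\mathcal D'(\R):\ \supp\mu\subset[-\lambda_0,\lambda_0],\ \lambda^2\mu\ge0\bigr\}.
\]
We call $\mu\in\mathscr M$ \emph{admissible} if neither $\lambda\mu\ge0$ nor $\lambda\mu\le0$. The main result is the following.

\begin{thm}\label{thm:class}
Let $n\ge3$. For every solution in $\mathscr A$, the potential $z$ has a trace. The map that sends a solution to this trace is a bijection from $\mathscr A$ onto the set of admissible distributions.
\end{thm}

\begin{rem}
The elements of $\mathscr M$ are exactly the distributions
\begin{equation}\label{eq:LK}
\langle\mu,\chi\rangle=c_0\chi(0)+c_1\chi'(0)+\int\frac{\chi(\lambda)-\chi(0)-\lambda\chi'(0)}{\lambda^2}\,\ud\nu(\lambda),
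\end{equation}
where $c_0,c_1\in\R$ and $\nu=\lambda^2\mu$ is a finite nonnegative measure on $[-\lambda_0,\lambda_0]$. Such a $\mu$ is admissible whenever $\nu$ charges $\{0\}$ or both open half-lines. The moduli space is therefore infinite-dimensional, in contrast with the case $n=2$.
\end{rem}

The support of the trace determines the type of the solution. For admissible $\mu$, the numbers $\lambda_-=\min\supp\mu$ and $\lambda_+=\max\supp\mu$ satisfy $\lambda_-\le0\le\lambda_+$.

\begin{thm}\label{thm:type}
Let $g(t)\in\mathscr A$ have trace $\mu$.
\begin{itemize}
\item[(i)] At the pole $y=\pm\infty$, the quantity $|t|R$ stays bounded as $t\to-\infty$ if and only if $\lambda_\pm\ne0$. The solution is of type I if and only if $\lambda_-<0<\lambda_+$.
\item[(ii)] Up to M\"obius transformations, time translations and parabolic rescalings, there is exactly one solution in $\mathscr A$ for which $|t|R$ is unbounded at both poles as $t\to-\infty$. Its trace is $\delta_0''$.
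\end{itemize}
\end{thm}

In particular, there are compact type II ancient Yamabe flows with positive sectional curvature. The solution in (ii) is a counterpart of Perelman's ancient oval for the Ricci flow, whose uniqueness was proved by Brendle--Daskalopoulos--Sesum \cite{BDS}. We do not treat solutions with sign-changing Ricci curvature, nor the boundary blow-up conjectured in \cite{CJWX}.

Finally, we describe the method and its sources. For Theorem \ref{thm:sym} we study weak limits of conformal metrics with $\Ric\ge0$, in the spirit of Gursky--Viaclovsky \cite{GV} and Ma--Qing \cite{MQ}. The flow rules out conical limits, as it does in Perelman's work \cite{P}. Symmetry then follows by reflection in spheres, as in \cite{CGS,Ye,LZ}.

For Theorem \ref{thm:class} we pass to the potential, following Pierre \cite{Pi}, and observe that $z$ solves an equation of Fisher--KPP type. Hamel--Nadirashvili \cite{HN} constructed entire solutions of the semilinear KPP equation from measures, and identified the solutions whose fronts are strictly faster than the minimal speed. Here we must include the minimal speed. We must also allow $z$ to change sign, which is the origin of the compensating terms in \eqref{eq:LK}. The Appell transformation \cite{W} turns $s\to-\infty$ into an initial trace problem on an interval. That trace exists in the $L^1$ space weighted by the first Dirichlet eigenfunction, the weight also used in \cite{CJWX}. The Dirichlet barrier in Lemma \ref{lem:rough} is modeled on Hamel--Nolen--Roquejoffre--Ryzhik \cite{HNRR}.

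Section \ref{sec:pre} collects facts about the flow and about a linear equation. Theorem \ref{thm:sym} is proved in Section \ref{sec:sym}. Section \ref{sec:trace} constructs the trace, and Section \ref{sec:class} proves Theorems \ref{thm:class} and \ref{thm:type}.

\section{Preliminaries}\label{sec:pre}

\subsection{The flow}
For a locally conformally flat Yamabe flow, Chow \cite{Ch} showed that
\[
\partial_tR_{ij}=(n-1)\Delta R_{ij}+\frac{\bigl((n-1)|\Ric|^2-R^2\bigr)g_{ij}+nRR_{ij}-n(n-1)R_{ik}R^k_j}{n-2}.
\]
Let $\kappa$ be the least eigenvalue of $\Ric$ with respect to $g$. Since $|\Ric|^2\ge\kappa^2+(R-\kappa)^2/(n-1)$, we have
\begin{equation}\label{eq:kappa}
\partial_tR=(n-1)\Delta R+R^2,\qquad \partial_t\kappa\ge(n-1)\Delta\kappa+2R\kappa-n\kappa^2,
\end{equation}
the inequality in the viscosity sense. Thus $\Ric\ge0$ is preserved, and then the strong maximum principle applies to $R$ and to $\kappa$.

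We recall two local estimates, due to Herrero--Pierre \cite{HP} and Bonforte--V\'azquez \cite{BV}.

\begin{lem}\label{lem:local}
Let $U>0$ be a smooth solution of the equation in \eqref{FDE} on $B_{2\rho}\times[t_0,t_1]$.
\begin{itemize}
\item[(i)] If $\chi\in C_c^\infty(B_{2\rho})$ is a sufficiently high power of a cutoff function, then $t\mapsto(\int U^p\chi)^{1-1/p}$ is Lipschitz, with a constant depending only on $n$ and $\chi$.
\item[(ii)] If $q>2n/(n-2)$, then $\sup_{B_\rho}U(\cdot,t)$ is bounded in terms of $n$, $q$, $\rho$, $\|U(\cdot,t_0)\|_{L^q(B_{2\rho})}$, and positive upper and lower bounds for $t-t_0$.
\end{itemize}
\end{lem}

The next lemma expresses the instability of the cylinder.

\begin{lem}\label{lem:neck}
For each $\varepsilon\in(0,1)$ there are $\ell>2$ and $\delta>0$ with the following property. Suppose that a Yamabe flow $g(t)=e^{2F}g_{\rm cyl}$ with $\Ric\ge0$ satisfies $\|\nabla F\|_{C^2}\le\delta$ on $\{|x|\le\ell\}$ for all $t\le t_0$. Then
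\[
\int_{\{|x|\le1\}}|t|\kappa\,\ud\mathrm{vol}_{\rm cyl}=O(|t|^{\varepsilon-1})\qquad\text{as }t\to-\infty .
\]
\end{lem}

\begin{proof}
We have $\partial_te^{2F}=-(n-1)(n-2)+O(\delta)$. Hence, for very negative $t$,
\[
e^{2F}=(n-1)(n-2)|t|(1+O(\delta)),\qquad |t|R=1+O(\delta).
\]
The eigenvalue $\kappa$ is simple, and $\zeta=|t|\kappa=O(\delta)$. By \eqref{eq:kappa},
\[
\zeta_s\ge A\Delta_{\rm cyl}\zeta+Y\cdot\nabla\zeta+(1-C\delta)\zeta,
\qquad \|A-\tfrac1{n-2}\|_{C^2}+\|Y\|_{C^1}\le C\delta .
\]
The function $\varphi=\cos^4(\pi x/2\ell)$ satisfies $\varphi''=\frac34\varphi'^2/\varphi-\pi^2\ell^{-2}\varphi$. Integration by parts and Young's inequality give
\[
\frac{\ud}{\ud s}\int\zeta\varphi\ge(1-C\delta-C\ell^{-2})\int\zeta\varphi\ge(1-\varepsilon)\int\zeta\varphi .
\]
Integrate from $s$ to a fixed time.
\end{proof}

\subsection{The linear equation}
We always write $r=-s\ge2$ and
\[
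\lambda=\frac y{2r},\qquad \tau=\frac1{4r},\qquad \xi=2r-|y|,\qquad L=\partial_s-\partial_y^2-1 .
\]
The \emph{cone} is the region $|y|\le2r$. The functions $e_\beta(y,s)=e^{\beta y+(1+\beta^2)s}$ solve $Le_\beta=0$. Set
\[
G=e^{-r+y^2/4r},\qquad \Gamma=e^{-2\xi/3}+e^{-2r/3},\qquad B=e_1+e_{-1}+e^{-4r/3}.
\]
Then
\begin{equation}\label{eq:G}
G\le e^{-3r/4}\quad\text{if }|y|\le r,\qquad G\le e^{-3\xi/4}\quad\text{if }r\le|y|\le2r .
\end{equation}
The Appell transform $\widehat w(\lambda,\tau)=\sqrt{r/\pi}\,w/G$ satisfies
\begin{equation}\label{eq:appell}
\widehat w_\tau-\widehat w_{\lambda\lambda}=4r^2\,\widehat{Lw},\qquad \widehat{w_y}=\lambda\widehat w+2\tau\widehat w_\lambda,
\end{equation}
and $\widehat{e_\beta}$ is the heat kernel with pole at $\beta$. Definition \eqref{eq:trace} says that $(1-\lambda^2)_+\widehat w\to\mu$ as $\tau\to0$. Note that
\begin{equation}\label{eq:B}
\int_{-1}^1(1-\lambda^2+\tau)\widehat B\,\ud\lambda\to0\qquad\text{as }\tau\to0 .
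\end{equation}

\begin{lem}\label{lem:rules}
Let $w$ be smooth and bounded in the cone. Assume that $w$ has trace $\mu$ and that
\begin{equation}\label{eq:edge}
\limsup_{\tau\to0}\int_{1/2\le|\lambda|\le1}(1-\lambda^2)|\widehat w|\,\ud\lambda<\infty .
\end{equation}
Then $w_y$ has trace $\lambda\mu$. If $w$ is also bounded outside the cone, then $w(y+y_0,s+s_0)$ has trace $e_\lambda(y_0,s_0)\mu$, and the convergence in \eqref{eq:trace} is locally uniform in $(y_0,s_0)$.
\end{lem}

\begin{proof}
Fix $C_0\ge0$, with $C_0=0$ for the first assertion. We claim that
\begin{equation}\label{eq:small}
\tau\int_{1/2\le|\lambda|\le1+C_0/r}|\widehat w|\,\ud\lambda\to0 .
\end{equation}
Indeed, the part where $\xi\ge A$ is at most $C/A$ by \eqref{eq:edge}, and the rest is at most $C_Ar^{-3/2}$.

Let $\varphi=(1-\lambda^2)_+\chi$. By \eqref{eq:appell},
\begin{equation}\label{eq:parts}
\int\varphi\,\widehat{w_y}\,\ud\lambda=\int(\lambda\varphi-2\tau\varphi')\widehat w\,\ud\lambda .
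\end{equation}
The term containing $\tau$ tends to zero, by \eqref{eq:small} near $\pm1$ and by the convergence of $\widehat w$ in the interior. This proves the first assertion.

For the second, let $k(y,r)=r^{-1/2}e^{r-y^2/4r}$. At time $s-s_0$, the integral \eqref{eq:trace} for the shifted function equals $\int\varphi_r\widehat w\,\ud\lambda$, where
\[
\varphi_r(\lambda)=\frac{k(y-y_0,r+s_0)}{k(y,r)}\,\varphi\Bigl(\frac{y-y_0}{2(r+s_0)}\Bigr),\qquad y=2r\lambda .
\]
The difference $\varphi_r-e_\lambda(y_0,s_0)\varphi$ is $O(1/r)$, is supported in $|\lambda|\le1+C_0/r$, and tends to zero in $C^\infty_{\rm loc}(-1,1)$. We conclude by \eqref{eq:small} and the Banach--Steinhaus theorem.
\end{proof}

Let $p_\tau(\lambda,\beta)$ be the Dirichlet heat kernel of $(-1,1)$. For a distribution $\mu$ supported in $[-1,1]$, define $H_\mu$ in the cone by
\[
\widehat{H_\mu}(\lambda,\tau)=\Bigl\langle\mu(\beta),\frac{p_\tau(\lambda,\beta)}{1-\beta^2}\Bigr\rangle .
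\]
For $\mu\in\mathscr M$, put $\|\mu\|=\sum_{j=0}^2|\langle\mu,\lambda^j\rangle|$. By \eqref{eq:LK}, $|\langle\mu,\chi\rangle|\le\|\mu\|\,\|\chi\|_{C^2[-1,1]}$.

\begin{lem}\label{lem:H}
\begin{itemize}
\item[(i)] If $\mu\in\mathscr M$, then $H_\mu$ has trace $\mu$, satisfies \eqref{eq:edge}, and
\[
|H_\mu|\le C\|\mu\|\min\{\Gamma,r^2G\}.
\]
\item[(ii)] Let $w$ have trace $\mu$. Assume that, for $s\le s_1$, we have $Lw\le K\Gamma^2$ in the cone and $w\le K$ on its lateral boundary, where $K\ge0$. Then $w\le H_\mu+CKB$ in the cone for $s\le s_1$.
\end{itemize}
The constants $C$ are absolute.
\end{lem}

\begin{proof}
(i) Since $\|p_\tau(\lambda,\cdot)\|_{C^3}\le C\tau^{-2}$, we have $|H_\mu|\le C\|\mu\|r^2G$. Split $\mu$ into a part supported in $(-\frac14,\frac14)$ and a nonnegative measure of mass at most $C\|\mu\|$. For $|\lambda|\ge\frac12$, the first part contributes $O(\|\mu\|)$ to $\widehat{H_\mu}$. For the second part we use the standard bounds
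\begin{equation}\label{eq:kernel}
p_\tau(\lambda,\beta)\le C\tau^{-3/2}(1-\lambda^2)(1-\beta^2),\qquad \int_{-1}^1(1-\lambda^2)p_\tau(\lambda,\beta)\,\ud\lambda\le1-\beta^2 .
\end{equation}
They give \eqref{eq:edge}, and $|H_\mu|\le C\|\mu\|(1+\xi)G$ for $|\lambda|\ge\frac12$. The bound by $\Gamma$ now follows from \eqref{eq:G}. The Dirichlet heat flow of $(1-\lambda^2)\chi$ converges to its datum in $C^1[-1,1]\cap C^2_{\rm loc}(-1,1)$, so the trace of $H_\mu$ is $\mu$.

(ii) The function $\widetilde B=\sum_\pm(2e_{\pm1}-e_{\pm1}^{4/3})+e^{-4r/3}$ satisfies $B\le\widetilde B\le2B$ and $L\widetilde B\ge\Gamma^2/18$ in the cone, and $\widetilde B\ge1$ on its lateral boundary. Let $w_\sigma$ solve $Lw_\sigma=0$ in the cone, with zero lateral data and $w_\sigma=w$ at time $\sigma$. By comparison, $w\le w_\sigma+18K\widetilde B$. By \eqref{eq:appell}, $\widehat{w_\sigma}$ is a Dirichlet heat flow. Hence $w_\sigma\to H_\mu$ as $\sigma\to-\infty$, by \eqref{eq:trace} and the Banach--Steinhaus theorem.
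\end{proof}

\section{Rotational Symmetry}\label{sec:sym}

Let $g(t)$ be an ancient solution with $\Ric\ge0$. Let $\mathscr K_0$ be the set of functions $f$ on $\Sp^n$ with mean zero such that $e^{2f}g_{\Sp^n}=c\,\Psi^*g(t_0)$ for some $c>0$, $t_0<T$ and M\"obius map $\Psi$. Such a metric is the value at time zero of the \emph{associated flow} $c\,\Psi^*g(t_0+t/c)$. Since $R\ge0$,
\begin{equation}\label{eq:super}
\Delta f+\tfrac{n-2}2|\nabla f|^2\le\tfrac n2 .
\end{equation}
Thus $\mathscr K_0$ is bounded in $H^1$, and $f\ge-C(n)$ by Green's representation. The closure $\mathscr K$ of $\mathscr K_0$ in $L^2$ is compact. It is invariant under M\"obius pullback of the metric followed by subtraction of the mean.

Given distinct points $P,P'$, identify $\Sp^n\setminus\{P,P'\}$ conformally with the cylinder, with $P$ at $x=-\infty$. Write $e^{2f}g_{\Sp^n}=e^{2F}g_{\rm cyl}$, and let $\overline F(x)$ be the mean of $F$ over $\Sp^{n-1}$. For smooth $F$,
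\[
\Ric(\partial_x,\partial_x)=-(n-1)F_{xx}-\Delta_{\Sp^{n-1}}F-(n-2)|\nabla_{\Sp^{n-1}}F|^2 .
\]
Averaging and using lower semicontinuity, we obtain, for all $f\in\mathscr K$,
\begin{equation}\label{eq:concave}
\overline F''+\frac{n-2}{n-1}\fint_{\Sp^{n-1}}|\nabla_{\Sp^{n-1}}F|^2\le0,\qquad |\overline F'|\le1 .
\end{equation}
Define the \emph{density}
\[
\gamma(P)=1-\overline F'(-\infty)=\lim_{\rho\to0}\frac1{|\log\rho|}\fint_{B_\rho(P)}f\in[0,2].
\]
The two expressions agree because $f$ is bounded below and the sets $\{x<x_0\}$ are asymptotic to balls centered at $P$. So $\gamma(P)$ does not depend on $P'$. By \eqref{eq:concave},
\begin{equation}\label{eq:sum}
\gamma(P)+\gamma(P')\le2,\quad\text{with equality only if $F$ is an affine function of $x$.}
\end{equation}

\begin{lem}\label{lem:reg}
Let $f_k\in\mathscr K_0$ converge to $f$, and let $\gamma(P)=0$. Then, along a subsequence, the associated flows converge smoothly to a Yamabe flow on $V\times[-t_1,0]$, for some neighborhood $V$ of $P$ and some $t_1>0$.
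\end{lem}

\begin{proof}
Use a stereographic chart centered at $P$. For a smooth metric $e^{2\phi}|\ud X|^2=U^{p-1}|\ud X|^2$ on $\Sp^n$ with $\Ric\ge0$, set
\[
\gamma(X,\rho)=-\rho\,\partial_\rho\fint_{\partial B_\rho(X)}\phi=c_n\rho^{2-n}\int_{B_\rho(X)}(-\Delta\phi).
\]
This is nondecreasing in $\rho$ by \eqref{eq:concave}. Also $-\Delta\phi\ge\frac{n-2}2|\nabla\phi|^2$. Therefore
\[
\rho'^{\,2-n}\int_{B_{\rho'}(X)}|\nabla\phi|^2\le C\gamma(X,2\rho)\le C\gamma(0,4\rho)\qquad\text{for }|X|,\rho'\le2\rho .
\]
By the Poincar\'e and John--Nirenberg inequalities, there is $\varepsilon_n>0$ such that $\gamma(0,4\rho)\le\varepsilon_n$ and an $L^1$ bound for $\phi$ give a bound for $U$ in $L^{2p}(B_\rho)$.

Since $\gamma(P)=0$, we may fix $\rho$ so that $\gamma_k(0,4\rho)\le\varepsilon\ll\varepsilon_n$ at time zero for large $k$. For $-1\le t\le0$ we have $U_k(t)\ge U_k(0)\ge c$ on $B_\rho$. Lemma \ref{lem:local}(i) then gives
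\[
\|\phi_k(t)-\phi_k(0)\|_{L^1(B_{\rho/2})}\le C\int_{B_{\rho/2}}\bigl(U_k(t)^p-U_k(0)^p\bigr)\le C|t| .
\]
Testing $-\Delta\phi_k(t)$ with a cutoff, we find $\gamma_k(0,\rho/4)\le C(n)\varepsilon+C|t|\le\varepsilon_n$ at $t=-2t_1$, if $t_1$ is small. Hence $U_k(-2t_1)$ is bounded in $L^{2p}(B_{\rho/16})$. By Lemma \ref{lem:local}(ii), the equation is uniformly parabolic near $P$ for $-\frac32t_1\le t\le0$, and interior estimates finish the proof.
\end{proof}

\begin{lem}\label{lem:cone}
For every $f\in\mathscr K$ and every $P$, we have $\gamma(P)\in\{0,1,2\}$.
\end{lem}

\begin{proof}
Suppose that $\theta=1-\gamma(P)$ satisfies $0<|\theta|<1$. By \eqref{eq:concave}, $F(x-j,\cdot)-\overline F(-j)\to\theta x$ in $L^2_{\rm loc}$ as $j\to\infty$. So some sequence $f_k\in\mathscr K_0$ converges to the cone $F=\theta x+\text{const}$. Let $e^{2F_k(t)}g_{\rm cyl}$ be the associated flows. By Lemma \ref{lem:reg}, they subconverge smoothly on $V\times[-t_1,0]$, for an open subset $V$ of the cylinder.

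Fix $t\in[-t_1,0]$. The conformal factors at time $t$ differ from elements of $\mathscr K_0$ by constants, and these constants are bounded because of the convergence on $V$. So $F_k(t)$ subconverges to a function $F^t\ge F$ satisfying \eqref{eq:concave}. A nonnegative concave function on $\R$ is constant. Hence $\overline{F^t}-\overline F$ is constant, and then $F^t-F$ is constant by \eqref{eq:concave}. The limit flow on $V$ is thus homothetic, so its scalar curvature is constant in space. But the scalar curvature of the cone is a positive multiple of $(1-\theta^2)e^{-2\theta x}$, a contradiction.
\end{proof}

Let $f(t)\in\mathscr K_0$ correspond to $g(t)$ with $\Psi$ the identity. A \emph{backward limit} is a limit of $f(t_k)$ with $t_k\to-\infty$. Its singular set is $\Sigma=\{\gamma>0\}$. By Lemma \ref{lem:cone} and \eqref{eq:sum}, $\Sigma$ has at most two points. If it has two, the limit is a cylinder. If some density equals $2$, the limit is flat. The convergence is smooth away from $\Sigma$.

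For a round ball $D\subset\Sp^n$, let $\iota_D$ be the inversion in $\partial D$. We say that $D$ is \emph{dominated} at time $t$ if $g(t)\le\iota_D^*g(t)$ in $D$. Both metrics solve the flow and they agree on $\partial D$. So a ball dominated at one time is dominated at all later times.

\begin{lem}\label{lem:spheres}
\begin{itemize}
\item[(i)] All backward limits have the same singular set $\Sigma$.
\item[(ii)] Let $g_\infty$ be the metric of a backward limit, and let $\overline D\cap\Sigma=\emptyset$. Suppose that $\iota_D^*g_\infty/g_\infty$ exceeds $1$ in $D$ and has nonzero normal derivative on $\partial D$. Then $D$ is dominated at all times.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $P$ be a regular point of the limit along $t_k$, and center the chart at $P$. The normalized factors satisfy $U_k+|\nabla\log U_k|\le C$ near $0$, and $U_k\ge c(1+|X|)^{2-n}$ everywhere. There is $\rho>0$ such that, for $|X_0|\le\rho$, the function $|X-X_0|^{(n-2)/2}U_k$ increases along rays in $B_\rho(X_0)$. Outside this ball, the Kelvin transform of $U_k$ in $\partial B_\delta(X_0)$ is at most $C(\delta/|X-X_0|)^{n-2}\le U_k$, for a fixed small $\delta$.

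Hence all these balls $B_\delta(X_0)$ are dominated at the times $t_k$, and so at all times. Domination implies $\partial_\nu\log U\ge-(n-2)/(2\delta)$ on $\partial B_\delta(X_0)$. Varying $X_0$, we bound $|\nabla f(t)|$ near $P$ for all $t$. So $P$ is regular for every backward limit.

(ii) By \eqref{eq:super} and the mean value inequality, $f(t_k)$ exceeds any given constant on a fixed neighborhood of $\Sigma$, for large $k$. This gives the required inequality near $\iota_D(\Sigma)$. In the rest of $\overline D$ it follows from smooth convergence. So $D$ is dominated at $t_k$ for all large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
\textbf{Case I: $\Sigma=\emptyset$.} The Yamabe functional $\mathrm{Vol}^{(2-n)/n}\int R$ is nonincreasing along the flow, and is stationary only if $R$ is constant in space. By Lemma \ref{lem:reg}, it has a finite limit as $t\to-\infty$, and it is constant along the limit flow. That flow is round by Obata's theorem \cite{O}. Round metrics minimize the functional, so it is constant along $g(t)$. Thus $g(t)$ is a shrinking sphere.

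\textbf{Case II: $\Sigma$ is one point.} We show that this is impossible. Place the point at $X=\infty$. If some backward limit is flat, then every Euclidean ball is dominated, by Lemma \ref{lem:spheres}(ii). The gradient bound above, with $\delta\to\infty$, gives $\nabla U=0$, which is absurd. So every backward limit has density $1$ at $\infty$.

Use $x=\log|X|$. On the compact set of backward limits, the continuous functions $\overline F(x+1)-\overline F(x)$ decrease to zero as $x\to\infty$. By Dini's theorem they do so uniformly. Let $\ell,\delta$ be as in Lemma \ref{lem:neck} with $\varepsilon=\frac12$, where we may take $\delta$ small. We claim that, for some $x_0$ and $t_0$,
\begin{equation}\label{eq:neck}
\|\nabla F(t)\|_{C^2(\{|x-x_0|\le\ell\})}\le\delta\qquad\text{for all }t\le t_0 .
\end{equation}
Otherwise the bound fails for $x_0=j$ at some time $t_j$, which we may choose so negative that $\sup_{[j/2,2j]}|\overline F'(\cdot,t_j)|\to0$. By \eqref{eq:concave} and Lemma \ref{lem:reg}, the normalized translates of $F(t_j)$ by $j$ then converge smoothly to a constant. This contradiction proves \eqref{eq:neck}.

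Take a limit flow on the closed ball $\{x\le x_0+\ell\}$ of $\R^n$, along a sequence $t_k\to-\infty$. At time zero it has $R>0$ and $\kappa=0$ on $\{|x-x_0|\le1\}$, by Lemma \ref{lem:neck}. By the strong maximum principle, $R>0$ and $\kappa=0$ in the whole open ball at that time. By \eqref{eq:neck}, the Euclidean factor $\phi=F-x$ has an interior maximum. There
\[
\Ric=-(n-2)D^2\phi-(\Delta\phi)|\ud X|^2\ge\frac R{2(n-1)}\,g>0,
\]
a contradiction.

\textbf{Case III: $\Sigma$ is two points.} Place them at $0$ and $\infty$. Every backward limit is a multiple of $|X|^{-2}|\ud X|^2$. For the ball $B_\delta(X_0)$ with $\delta<|X_0|$, the hypothesis of Lemma \ref{lem:spheres}(ii) reduces to
\[
|X_0|^2\Bigl(\frac1\rho+\frac\rho{\delta^2}\Bigr)+2X_0\cdot\omega>0\qquad\text{for }0<\rho\le\delta,\ |\omega|=1,
\]
which is true. Letting such balls exhaust a half-space, we see that every half-space with $0$ on its boundary is dominated. Hence $g(t)$ is $O(n)$-invariant.

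Moreover, $\nabla F(t)\to0$ in $C^\infty_{\rm loc}$, so $\partial_te^{2F}\to-(n-1)(n-2)$. This says that $v\to1$ in $C^\infty_{\rm loc}$, with $v$ as in \eqref{eq:v}. Finally, $R>0$, and $\kappa=R/n$ at the poles. So $\kappa>0$ everywhere by the strong maximum principle. Thus $F_{xx}<0$ and $|F_x|<1$, which means that the sectional curvatures are positive.
\end{proof}

\section{Backward Traces}\label{sec:trace}

\subsection{Basic estimates}
Consider an $O(n)$-invariant flow on $\Sp^n$ with $\Ric\ge0$. Put
\[
\A=1-\alpha^{-1}\partial_y^2,\qquad h=-v_y/v .
\]
Smoothness at the poles gives $v\asymp e^{-b|y|}$ at each time. The condition $\Ric\ge0$ says that $\log v$ is concave in $y$, and so $|h|\le b$. The flow reads
\begin{equation}\label{eq:flow}
\partial_sv^p=(1+\alpha)(v^p-\A v).
\end{equation}
By \eqref{eq:z}, $\A z=1-v^p$. Therefore
\begin{equation}\label{eq:KPP}
z_s=(1+\alpha)(z+v-1),\qquad Lz=-Q,\qquad Q:=\alpha\bigl(v^p-1-p(v-1)\bigr)\ge0 .
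\end{equation}
Also $z<1$, and $z\to1$ as $|y|\to\infty$. The function $1-z=\A^{-1}v^p$ is log-concave, being a convolution of log-concave functions.

\begin{lem}\label{lem:basic}
Fix a time, and let $C=C(n)$.
\begin{itemize}
\item[(i)] If $z\ge-1$ on $I=[y-3,y+3]$, then $|v-1|+|v_y|\le C\sup_I|z|$ at $y$. Hence $Q+|Q_y|\le C\sup_I|z|^2$ at $y$.
\item[(ii)] If $v^p\le1+\delta$ on $\R$, where $0\le\delta\le1$, then $\tilde z=z+2\delta$ satisfies
\[
|z|\le\tilde z,\qquad |\tilde z_y|\le b\tilde z,\qquad |1-v^p|\le2\tilde z,\qquad Q\le C\tilde z^2 .
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) Since $|h|\le b$, we have $v^p\le C(1-z)\le C$. So we may assume that $\delta=\sup_I|z|$ is small. Testing $\A z=1-v^p$ with bump functions, we find a point with $|v-1|\le C\delta$ in every subinterval of $I$ of length $\frac12$. Concavity of $\log v$ gives the claim.

(ii) The function $\A\tilde z=1-v^p+2\delta$ is at least $|1-v^p|$. The first two bounds follow from \eqref{eq:z}. Since $v$ is unimodal, $\A\tilde z\ge\A\tilde z(y)$ on one of the two half-lines issuing from $y$. Hence $\tilde z\ge\frac12\A\tilde z$.
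\end{proof}

In the rest of this section the solution belongs to $\mathscr A$, constants may depend on it, and $r$ is large. The set $\Sigma$ is $O(n)$-invariant, so it consists of the two poles, and $v\to1$ in $C^\infty_{\rm loc}$.

\begin{lem}\label{lem:center}
Let $\omega(s)=|v(0,s)-1|+|h(0,s)|$. For every $\varepsilon>0$,
\[
\omega(s)+|z(0,s)|\le C_\varepsilon e^{(1-\varepsilon)s},\qquad \sup_yv^p-1\le Cr\,\omega(s).
\]
\end{lem}

\begin{proof}
On compact sets, $|t|\kappa=v^{1-p}h_y/(2\alpha)$ for large $r$. Lemma \ref{lem:neck} gives $\int_{-1}^1h_y\,\ud y=O(e^{(1-\varepsilon)s})$. By \eqref{eq:flow},
\[
(\log v)_s=\alpha(1-v^{1-p})-v^{1-p}(h_y-h^2),\qquad h_s=v^{1-p}h+\bigl(v^{1-p}(h_y-h^2)\bigr)_y .
\]
Let $\bar h$ be the average of $h$ against a bump function supported in $(-1,1)$. Then $\bar h'=(1+o(1))\bar h+O(e^{(1-\varepsilon)s})$. Integrating from $s$ to a fixed time gives $h=O(e^{(1-2\varepsilon)s})$ on $[-1,1]$. The same argument then applies to $\log v$. It also applies to $z(0,s)$, by the first equation in \eqref{eq:KPP}.

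Let $u=|t|^\alpha v$, so that $\partial_tu^p=-(1+\alpha)\A u$. Since $\A e^{-by}=0$, Kato's inequality shows that $\int(-\partial_yu^p)_+e^{-by}\,\ud y$ is nonincreasing in $t$. If $y_m\ge0$ is a maximum point of $v(\cdot,s)$, it follows that
\[
0<c\le e^{-by_m}\max u^p\le Ce^{(1+\alpha)r}e^{(p\omega-b)y_m},
\]
where we used log-concavity. Thus $y_m\le Cr$, and by reflection $|y_m|\le Cr$ in all cases. Log-concavity now gives the second estimate.
\end{proof}

\begin{lem}\label{lem:rough}
Let $M(r)$ be nondecreasing. Assume that $r\le M\le e^{r/12}$ and $\sup_yv^p\le1+Me^{-r}$ for all large $r$. Then
\[
z+2Me^{-r}\le CM^{12}G .
\]
\end{lem}

\begin{proof}
Fix $r$, and freeze $M=M(r)$. Put $s_1=-6\log M$ and $\ell=s_1+r\ge r/2$. For $-r\le s\le s_1$, the function $\tilde z=z+2Me^s$ satisfies $L\tilde z\ge-C_0\tilde z^2$, by Lemma \ref{lem:basic}(ii). By Lemma \ref{lem:center}, $\tilde z(0,s_1)\le Cr^{-3}$.

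Let $y_0=2\beta\ell$ with $0\le\beta\le1$. Set $\theta=s+r\in[0,\ell]$ and $\eta=1+y_0-2\beta\theta-y$. In $\{\eta>0\}$ define
\[
\underline z=\frac1\ell\,e^{-C_0\theta/\ell}\,e^{(1-\beta^2)(\theta-\ell)-\beta\eta}\,\frac{\eta}{(1+\theta)^{3/2}}\,e^{-\eta^2/4(1+\theta)} .
\]
Then $0\le\underline z\le1/\ell$ and $L\underline z=-C_0\underline z/\ell\le-C_0\underline z^2$. Moreover, $\underline z$ vanishes at $\eta=0$, and $\underline z(0,s_1)\ge cr^{-5/2}>\tilde z(0,s_1)$. By the comparison principle, $\tilde z<\underline z$ at some point at time $-r$. Since $|\tilde z_y|\le b\tilde z$, we obtain
\[
\tilde z(y_0,-r)\le Ce^{-\ell+y_0^2/4\ell}\le Ce^{2(r-\ell)}G=CM^{12}G .
\]
For $y_0\ge2\ell$ the estimate is trivial, because then $M^{12}G\ge1$. Negative $y_0$ are treated by reflection.
\end{proof}

\subsection{Existence of the trace}
We first work strictly inside the cone.

\begin{lem}\label{lem:interior}
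As $\tau\to0$, $\widehat z$ converges in $\mathcal D'(-1,1)$ to a distribution whose product with $\lambda^2$ is nonnegative. For $\lambda$ in a compact subset of $(-1,1)\setminus\{0\}$, $\widehat z$ is bounded in $L^1$ and $|z|\le CG$. Moreover, $\sup_yv^p\le1+r^3e^{-r}$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:center}, Lemma \ref{lem:rough} applies with $M=e^{\varepsilon r}$ for every small $\varepsilon$. Let $\lambda$ range over a compact subset of $(-1,1)$. There $|v-1|\le Ce^{12\varepsilon r}G$ is exponentially small, and interior estimates for \eqref{eq:flow} give the same bound for $v_y$ and $v_{yy}$. Thus, for some $c>0$,
\[
Q+|Q_{yy}|+z_y^2\le e^{-cr}G .
\]
Put $w=z_{yy}$. Log-concavity of $1-z$ gives $w\ge-z_y^2/(1-z)$. After decreasing $c$, we have
\[
\widehat w\ge-e^{-cr},\qquad |\widehat w_\tau-\widehat w_{\lambda\lambda}|\le e^{-cr}.
\]
Test the equation with compactly supported functions $\varphi\ge0$ satisfying $\varphi''\ge-C\varphi$, and integrate from $\tau$ to a fixed time. This shows that $\widehat w$ is bounded in $L^1_{\rm loc}(-1,1)$ as $\tau\to0$. By the equation, it converges to a measure $\nu\ge0$.

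Fix $\lambda_1\in(0,1)$ and a cutoff $\chi$ equal to $1$ near $[-\lambda_1,\lambda_1]$. Duhamel's formula for $\chi\widehat w$ gives
\[
z_{yy}=\int e_\beta\,\chi(\beta)\,\ud\nu(\beta)+O(e^{-cr}G)\qquad\text{for }|\lambda|\le\lambda_1 .
\]
Define $m_0$ by \eqref{eq:LK}, with the measure $\chi\nu$ and $c_0=c_1=0$. The function $D=e^{-s}(z-\langle m_0(\beta),e_\beta\rangle)$ satisfies $D_s=D_{yy}-e^{-s}Q$. Hence $|D_s|+|D_{yy}|\le Ce^{-cr+y^2/4r}$. So $D(0,s)$ and $D(1,s)$ converge exponentially fast as $s\to-\infty$. Integrating twice in $y$ and decreasing $c$, we find
\[
z=\langle m_1(\beta),e_\beta\rangle+O(e^{-cr}G)\qquad\text{for }|\lambda|\le\lambda_1,
\]
where $m_1-m_0$ is a linear combination of $\delta_0$ and $\delta_0'$.

The first two assertions follow, since $\widehat{e_\beta}$ is the heat kernel. Also $|z|\le Cre^{-r}$ for $|y|\le3$. Lemmas \ref{lem:basic}(i) and \ref{lem:center} give the last assertion.
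\end{proof}

From now on $\tilde z=z+2r^3e^{-r}$, so that $\tilde z\le Cr^{36}G$. The next step reaches the boundary of the cone, which corresponds to fronts with the critical KPP speed.

\begin{thm}\label{thm:trace}
For every solution in $\mathscr A$, the potential $z$ has a trace $\mu\in\mathscr M$ and satisfies \eqref{eq:edge}. For large $r$,
\[
|z|\le C\Gamma,\qquad Q+|Q_y|\le C\Gamma^2 .
\]
If $b<1$, then also $\tilde z\le Ce_{\pm b}$ for $\pm y\ge2br$.
\end{thm}

\begin{proof}
We work on $I=[\frac12,1]$; the interval $-I$ is treated in the same way. Let
\[
\Phi(\lambda)=\sin\bigl(2\pi(1-\lambda)\bigr),\qquad N(\tau)=1+\int_I|\widehat z|\,\Phi\,\ud\lambda .
\]
On $I$ we have $\widehat z\ge-e^{-r/5}$. At both endpoints $|\widehat z|\le C\tau^{-1/2}$: at $\frac12$ by Lemma \ref{lem:interior}, and at $1$ because $G=1$ there. Since $\widehat z$ is a subsolution of the heat equation, the analogue of \eqref{eq:kernel} on $I$ gives
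\[
\widehat z\le C\tau^{-1/2}+C\tau^{-3/2}(1-\lambda)N(\tau/2).
\]
In the original variables,
\begin{equation}\label{eq:near}
\tilde z\le CN(\tau/2)(1+\xi)G\qquad\text{for }r\le y\le2r .
\end{equation}
As $\tilde z$ is bounded, $Q\le C\tilde z^{1+\delta}$ for every $\delta\in(0,1)$. By \eqref{eq:near} and \eqref{eq:G},
\[
4r^2\int_I\widehat Q\,\Phi\,\ud\lambda\le Cr^{1/2}\int_0^r\xi\,\frac QG\,\ud\xi\le C_\delta\,\tau^{-1/2}N(\tau/2)^{1+\delta}.
\]
Testing \eqref{eq:appell} with $\Phi$, we arrive at
\begin{equation}\label{eq:boot}
\Bigl|\frac{\ud}{\ud\tau}\int_I\widehat z\,\Phi\,\ud\lambda\Bigr|\le CN(\tau)+C_\delta\,\tau^{-1/2}N(\tau/2)^{1+\delta}.
\end{equation}
Suppose that $N\le C\tau^{-A}$ for some $A\ge0$, which holds with $A=37$. Taking $\delta$ with $A\delta\le\frac18$, we deduce from \eqref{eq:boot} that $N\le C(1+\tau^{1/4-A})$. After finitely many steps, $N$ is bounded. This proves \eqref{eq:edge}.

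By \eqref{eq:boot} again, the total mass of $\widehat z\,\Phi\,\ud\lambda$ on $I$ converges. Together with Lemma \ref{lem:interior}, this shows that these measures converge weakly on the closed interval $I$. The limit is nonnegative, and it may have an atom at $1$. Hence $z$ has a trace $\mu$, supported in $[-1,1]$, with $\lambda^2\mu\ge0$.

The bound $|z|\le C\Gamma$ follows from \eqref{eq:G}, \eqref{eq:near} and $\tilde z\le Cr^{36}G$. Lemma \ref{lem:basic}(i) then bounds $Q$ and $Q_y$.

Finally, let $b<1$. At $y=2br$ we have $\tilde z\le CG=Ce_b$ by Lemma \ref{lem:interior}. Since $|\tilde z_y|\le b\tilde z$, the bound $\tilde z\le Ce_b$ extends to $y\ge2br$. The same holds on the left. Therefore $\supp\mu\subset[-b,b]$.
\end{proof}

The symmetries of the flow act simply on traces. M\"obius dilations and parabolic rescalings replace $v$ by $v(y+y_0,s+s_0)$. Replacing $g(t)$ by $g(t+t_0)$ replaces $1-z$ by $(1-t_0e^s)^{1+\alpha}\bigl(1-z(y,s-\log(1-t_0e^s))\bigr)$. By Lemma \ref{lem:rules}, the new traces are, respectively,
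\begin{equation}\label{eq:action}
e^{\lambda y_0+(1+\lambda^2)s_0}\mu\qquad\text{and}\qquad\mu+(1+\alpha)t_0\,\delta_0 .
\end{equation}

\section{Classification}\label{sec:class}

\subsection{Uniqueness}
We prove a comparison principle with data at $s=-\infty$.

\begin{thm}\label{thm:comp}
Let $z_1,z_2$ be the potentials of solutions in $\mathscr A$. Let $d$ be one of $z_1-z_2$ and $\pm\partial_yz_1$. If the trace of $d$ is nonpositive, then $d\le0$ for all sufficiently negative $s$.
\end{thm}

\begin{proof}
Fix a very negative $s_0$, and let $s\le s_0$. After multiplying $d$ by a positive constant, we have $|d|\le1$. Also $d\to0$ as $|y|\to\infty$, locally uniformly in $s$. By Theorem \ref{thm:trace} and Lemma \ref{lem:H}(ii),
\begin{equation}\label{eq:K}
d\le K(e_1+e_{-1})+Ce^{4s/3}
\end{equation}
in the cone, for some $K\ge1$. This also holds outside the cone, where $e_1+e_{-1}\ge1$. By \eqref{eq:KPP},
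\[
\mathcal Pd:=Ld+(a-\alpha)\A d=0,\qquad a=(1+\alpha)\frac{v_1-v_2}{v_1^p-v_2^p}.
\]
Here $a$ is read as $\alpha v_1^{1-p}$ where $v_1=v_2$, and also when $d=\pm\partial_yz_1$. By Lemma \ref{lem:interior}, $a\ge\alpha-e^{s/2}\ge\alpha/2$. Put $\Lambda(s)=\exp(4e^{s/2})\le\frac65$. Then
\begin{equation}\label{eq:barrier}
\mathcal P(\Lambda F)\ge0\qquad\text{whenever }LF=0\text{ and }0\le\A F\le2F .
\end{equation}

\textbf{Case I: $n\ge6$.} Here $\alpha\ge1$. The functions $f_\pm=3Ke_{\pm1}/(2+Ke_{\pm1})$ satisfy $f_\pm\ge\min\{1,Ke_{\pm1}\}$ and $|\partial_y^2f_\pm|\le f_\pm$. Let $F_\sigma$ solve $LF_\sigma=0$ on $\R$ with datum $f_++f_-+Ce^{4\sigma/3}$ at time $\sigma$. Then $0\le\A F_\sigma\le2F_\sigma$, and so $d\le\Lambda F_\sigma$.

We can write $f_+=\frac32Ke_1\,\psi(y+2s)$, where $\psi(-\infty)=1$ and $\psi(+\infty)=0$. Its evolution is $\frac32Ke_1$ times the heat evolution of $\psi$ over the time $s-\sigma$, evaluated at $y+2s$. The last factor tends to $\frac12$ as $\sigma\to-\infty$. Therefore
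\[
d\le\tfrac34\Lambda K(e_1+e_{-1})\le\tfrac9{10}K(e_1+e_{-1}).
\]
This argument works for any $K>0$ in \eqref{eq:K}. Iterating it gives $d\le0$.

\textbf{Case II: $n\le5$.} Here $b<1$. Fix $2b<c_2<c_1<1+b$, and put $c_b=b+1/b$ and $\eta=c_br-y$, so that $e_b=e^{-b\eta}$. By \eqref{eq:K},
\begin{equation}\label{eq:inner}
d\le o(1)(e_b+e_{-b}+e_0)\qquad\text{for }|y|\le c_1r,\text{ as }r\to\infty .
\end{equation}
Consider $\rho=d/e_b$ in the region $y\ge c_1r$. By Theorem \ref{thm:trace} and Lemma \ref{lem:basic}(ii), $\rho$ is bounded there, and there is $A_0$ such that $2ba/\alpha\le c_2$ when $\eta\ge A_0$. By \eqref{eq:inner}, $\rho\le o(1)$ on $y=c_1r$. The equation for $\rho$ is
\[
\mathcal P_0\rho:=\rho_s-\frac a\alpha(\rho_{yy}+2b\rho_y)=0 .
\]
If $k$ is large, the function $\Pi=y-c_2r-e^{k(A_0-\eta)}$ satisfies
\[
\mathcal P_0\Pi=c_2-\frac{2ba}\alpha+e^{k(A_0-\eta)}\Bigl[\frac a\alpha(k^2+2bk)-kc_b\Bigr]\ge0,
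\]
because the bracket is at least $2a/\alpha$.

Fix $A>0$. In the region $c_1r\le y\le c_br+A$ we have $\Pi\ge(c_1-c_2)r-C_A$. On the lateral boundary of this region, $\rho\le e^{-bA}$ for large $r$. By the maximum principle, there is $r_A$ such that $\rho\le e^{-bA}+\varepsilon\Pi$ in the region for $r\ge r_A$ and every $\varepsilon>0$. To the right of the region, $\rho\le1/e_b\le e^{-bA}$.

The same argument applies on the left, so \eqref{eq:inner} holds uniformly in $y\in\R$. Applying \eqref{eq:barrier} to $F=e_b+e_{-b}+e_0$, we conclude that $d\le0$.
\end{proof}

\subsection{Existence}
The first lemma shows how admissibility closes the ends of a limit.

\begin{lem}\label{lem:close}
Let $v_k$ come from $O(n)$-invariant flows on $\Sp^n$ with $\Ric\ge0$, defined for $\sigma_k\le s\le s_1$, where $\sigma_k\to-\infty$. Assume that $v_k(0,s)\ge\frac12$ and $v_k^p\le Ce^{b|y|/2}$. Then, along a subsequence, $v_k\to v$ and $z_k\to z$ in $C^\infty_{\rm loc}$, and $v,z$ are related by \eqref{eq:z}.

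Suppose further that $|z-H_\mu|\le KB$ in the cone, where $\mu\in\mathscr M$, and that $\lambda\mu\le0$ fails. Then there is $s_2=s_2(\mu,K,s_1)$ such that, for $s\le s_2$, the metrics also converge smoothly near the pole $y=+\infty$. The same holds at $y=-\infty$ if $\lambda\mu\ge0$ fails.
\end{lem}

\begin{proof}
The first part follows from $|h_k|\le b$, interior estimates and dominated convergence.

By \eqref{eq:B}, \eqref{eq:parts} and Lemmas \ref{lem:rules} and \ref{lem:H}(i), $z_y$ has trace $\lambda\mu$. For each test function, the rate of convergence depends only on $\mu$ and $K$. Choose $\chi\ge0$ with $\langle\lambda\mu,\chi\rangle>0$. It follows that, for a suitable $s_2$ and every $s\le s_2$, we have $z_y>0$ somewhere, and hence $v_y<0$ somewhere.

Fix such an $s$. By log-concavity, $v_k(y,s)\le Ce^{-\delta y}$ for $y\ge0$ and large $k$, with $\delta>0$. Also $v_k\ge\frac12e^{-by}$. In a chart centered at the pole, these bounds read
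\[
c\le U_k\le C|X|^{2b\delta-(n-2)/2}.
\]
Thus $U_k$ is locally bounded in $L^q$ for some $q>2n/(n-2)$. Lemma \ref{lem:local}(ii) gives uniform parabolicity near the pole at later times. Since $s$ can be arbitrarily negative, the lemma follows.
\end{proof}

\begin{lem}\label{lem:atomic}
Let $\mu=m_0\delta_0+\sum_{i=1}^Jm_i\delta_{\beta_i}$, where $m_0\in\R$, and $m_i>0$ and $0<|\beta_i|<\lambda_0$ for $i\ge1$. If both signs occur among the $\beta_i$, then $\mu$ is the trace of a solution in $\mathscr A$.
\end{lem}

\begin{proof}
By \eqref{eq:action}, we may assume that $m_0=0$. Choose $\delta\in(0,1)$ with $(1+\delta)|\beta_i|<\lambda_0$ for all $i$, and set
\[
H=\sum_i\frac{m_i}{1-\beta_i^2}\,e_{\beta_i},\qquad \phi=\A H,\qquad E=\sum_ie_{\beta_i}^{1+\delta}.
\]
Then $\phi\asymp H$, the function $\phi$ is convex in $y$, and $|\phi_y|\le\phi$. Moreover, $\A^{-1}E\le CE$ and
\[
LE=\delta\sum_i\bigl(1-(1+\delta)\beta_i^2\bigr)e_{\beta_i}^{1+\delta}\ge cE .
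\]

For very negative $\sigma$, the set $\{\phi(\cdot,\sigma)\le b/2\}$ is a nondegenerate compact interval. Extend $\phi(\cdot,\sigma)/p$ from it to a smooth convex function $\psi\ge0$, with $\psi'=\pm b$ near $\pm\infty$. Then $v(\cdot,\sigma)=e^{-\psi}$ defines a smooth metric on $\Sp^n$ with $\Ric\ge0$. Run the flow from this metric. Comparison with the cylinder gives $v\le1$.

At time $\sigma$ we have $|1-v^p-\phi|\le CE$, and hence $|z-H|\le CE$. Since $Lz\le0$, the bound $z\le H+CE$ persists. As $z\le1$, it gives $z\le CH$. By Lemma \ref{lem:basic}(ii), $Q\le C\min\{1,H\}^2\le CE$. A second comparison yields
\[
|z-H|\le CE,
\]
with $C$ independent of $\sigma$. In particular, $z(0,s)\le\frac14$ for $s\le s_1$, with $s_1$ independent of $\sigma$. So the flow does not vanish before $s_1$, and $v(0,s)\ge\frac12$.

Let $\sigma\to-\infty$, using Lemma \ref{lem:close}. The limit has trace $\mu$, because $E$ has trace zero. In the cone it satisfies $Q\le CH^2\le C\Gamma^2$, so $|z-H_\mu|\le CB$ by Lemma \ref{lem:H}(ii). Lemma \ref{lem:close} closes both ends. The limit is not a shrinking sphere, since $z\to0$ locally as $s\to-\infty$.
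\end{proof}

To pass to general traces, we need estimates that depend only on $\|\mu\|$.

\begin{lem}\label{lem:uniform}
For each $A>0$ there are $s_1$ and $K$, depending only on $n$ and $A$, with the following property. Every solution in $\mathscr A$ whose trace satisfies $\|\mu\|\le A$ is defined for all $s\le s_1$, and for these times
\[
|z-H_\mu|\le KB\ \text{ in the cone},\qquad v(0,s)\ge\tfrac12,\qquad v^p\le2e^{b|y|/2}.
\]
\end{lem}

\begin{proof}
All constants below depend only on $n$ and $A$. Since $Lz\le0$ and $z\le1$, Lemma \ref{lem:H} gives $z\le H_\mu+CB\le C\Gamma$ in the cone. Hence $z(0,s)\le\frac12$ for $s\le s_1$, and the solution does not vanish before $s_1$.

Suppose that, for some $s'\le s_1$,
\begin{equation}\label{eq:lower}
z\ge-e^{-2r/3}\qquad\text{for }|y|\le2r+3,\ s\le s' .
\end{equation}
By Lemma \ref{lem:interior}, this holds if $s'$ is negative enough. Lemma \ref{lem:basic}(i) then gives $Q\le C\Gamma^2$ in the cone for $s\le s'$. By Lemma \ref{lem:H}, $|z-H_\mu|\le KB$ there, and in particular $|z|\le Cr^2e^{-r}$ for $|y|\le3$. Since $1-z$ is log-concave,
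\[
z\ge-Cr^3e^{-r}\qquad\text{for }|y|\le2r+3,\ s\le s' .
\]
After decreasing $s_1$, this strictly improves \eqref{eq:lower}. By continuity, \eqref{eq:lower} holds with $s'=s_1$. The bounds for $v$ follow from Lemma \ref{lem:basic}(i) at $y=0$ and log-concavity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
By Theorem \ref{thm:trace}, the trace $\mu$ exists and belongs to $\mathscr M$. If $\pm\lambda\mu\le0$, then $\pm z_y\le0$ at early times, by Lemma \ref{lem:rules} and Theorem \ref{thm:comp}. This is impossible, because $z<1$ and $z\to1$ at both ends. So $\mu$ is admissible. Two solutions with the same trace agree at early times by Theorem \ref{thm:comp}, and hence at all times.

Conversely, let $\mu$ be admissible. In \eqref{eq:LK}, approximate $\nu$ by finitely supported measures on $\{0<|\lambda|<\lambda_0\}$ that charge both sides. The resulting distribution is a positive atomic measure plus $\chi\mapsto c\chi(0)+c'\chi'(0)$. Approximate $c'\chi'(0)$ by $|c'|(\chi(\pm\varepsilon)-\chi(0))/\varepsilon$, using the sign of $c'$. A diagonal argument gives distributions $\mu_k$ as in Lemma \ref{lem:atomic}, with $\mu_k\to\mu$ and $\|\mu_k\|\to\|\mu\|$.

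Apply Lemmas \ref{lem:uniform} and \ref{lem:close} to the corresponding solutions. Since $H_{\mu_k}\to H_\mu$ pointwise, the limit satisfies $|z-H_\mu|\le KB$. It has trace $\mu$ by \eqref{eq:B} and Lemma \ref{lem:H}(i). Both ends close because $\mu$ is admissible, and $z\to0$ locally as $s\to-\infty$. The maximal extension of the limit is the required element of $\mathscr A$.
\end{proof}

\subsection{Curvature at the poles}

\begin{proof}[Proof of Theorem \ref{thm:type}]
Suppose first that $\lambda_+=0$. Fix $c>0$. As $r\to\infty$, we have $\|e_\lambda(cr,-r)\mu\|\to0$ by \eqref{eq:LK}, since $\supp\mu\subset[-1,0]$. By \eqref{eq:action} and Lemma \ref{lem:uniform}, $v(cr,s_1-r)\ge\frac12$ for large $r$. Since $e^{by}v$ is nondecreasing in $y$,
\[
\lim_{y\to\infty}e^{by}v(y,s_1-r)\ge\tfrac12e^{bcr}.
\]
As $c$ is arbitrary, the metric at the pole grows faster than every power of $|t|$ as $t\to-\infty$. The equation $\partial_tg=-Rg$ shows that $|t|R$ is unbounded there.

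Suppose next that $\lambda_+>0$. Define $Y(r)$ by
\[
\int_{\{\lambda\ge\lambda_+/2\}}e_\lambda(Y(r),-r)\,\ud\mu(\lambda)=1 .
\]
Put $c_+=\lambda_++1/\lambda_+$. Since $\lambda_+\le1$,
\[
c_+\lambda-1-\lambda^2=-(\lambda_+-\lambda)(\lambda_+^{-1}-\lambda)<0\qquad\text{for }\lambda<\lambda_+ .
\]
By Laplace's method, $Y(r)/r\to c_+$ and $e_\lambda(Y(r),-r)\mu\to\delta_{\lambda_+}$.

Let $r_k\to\infty$, and apply Lemmas \ref{lem:uniform} and \ref{lem:close} to $v(y+Y(r_k),s-r_k)$. The time $s_2$ does not depend on the sequence. Hence $|t|R$ is bounded on $\{y\ge Y(r)\}$ at time $s_2-r$, uniformly for large $r$. Moreover, $v(Y(r),s)\ge\frac12$ for $s\le s_2-r$. The pole $y=-\infty$ is treated in the same way.

If $\lambda_-<0<\lambda_+$, then $\frac12\le v\le2$ between the two regions just described, by log-concavity and Lemma \ref{lem:interior}. Interior estimates for \eqref{eq:flow} bound $|t|R$ there as well. Since $|\mathrm{Rm}|\le CR$, the solution is of type I. This proves (i).

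By (i), $|t|R$ is unbounded at both poles exactly when $\supp\mu=\{0\}$. The admissible distributions with this support are $c_0\delta_0+c_1\delta_0'+c_2\delta_0''$ with $c_2>0$. By \eqref{eq:action}, they form the orbit of $\delta_0''$ under M\"obius dilations, parabolic rescalings and time translations. Assertion (ii) now follows from Theorem \ref{thm:class}.
\end{proof}

\end{document}
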